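# Holomorphic moduli of Danielewski surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for all sufficiently large $d$, two smooth Danielewski surfaces $xy=p(z)$ and $xy=q(z)$ of degree $d$ are biholomorphic only if they are algebraically isomorphic. Thus, for these Gizatullin surfaces, the configuration invariant of Flenner, Kaliman and Zaidenberg depends only on the underlying complex manifold. It follows that their holomorphic $\mathbb C^*$-action is unique up to conjugation, and that Stein surfaces with the density property have moduli of arbitrarily large dimension. The proof recovers the configuration from the Kähler–Einstein metrics of a Runge exhaustion.

## 1. Introduction

The classification of $\mathbb C^*$-actions on smooth affine surfaces in [FKZ] rests on a continuous invariant of Gizatullin surfaces, the *configuration invariant*. It is defined through a completion of the surface, which a transcendental isomorphism need not respect. This leads to the question whether it is an invariant of the complex manifold.

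The basic case is that of the Danielewski surfaces
$$X_a=\Big\{xy=\prod_{j=1}^d(z-a_j)\Big\}\subset\mathbb C^3,\qquad a_1,\dots,a_d\ \text{pairwise distinct}.$$
These are the smooth Gizatullin surfaces with zigzag $[[0,0,-d]]$. Their configuration invariant is the class $[a]$ of the set $\{a_j\}$ modulo $\operatorname{Aut}(\mathbb A^1)$. We prove the following result.

**Theorem 1.0.1.** *There is $d_0$ such that for $d\ge d_0$ and any two configurations $a,b$ of $d$ points the following are equivalent.*

1. *$[a]=[b]$.*
2. *$X_a$ and $X_b$ are isomorphic as algebraic surfaces.*
3. *$X_a$ and $X_b$ are biholomorphic.*
4. *$X_a$ is biholomorphic to a Runge domain in $X_b$.*

The constant $d_0$ comes from compactness arguments and is not explicit. We do not settle the degrees $3\le d<d_0$, nor the case of longer zigzags.

**1.0.2.** The equivalence of (1) and (2) is known, see [ML], [Da] and [FKZ, §3]. The usual holomorphic invariants do not separate the surfaces $X_a$ of a given degree. They are Stein deformation equivalent, and their cylinders $X_a\times\mathbb A^1$ are isomorphic by Danielewski's argument [Dan]. They have the density property [KK], so their Kobayashi pseudometrics and Eisenman measures vanish.

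Diffeomorphic Stein manifolds with the density property were recently distinguished by symplectic homology [Go], which is constant under Stein deformation. To our knowledge, no two surfaces $X_a$ of the same degree were known to be non-biholomorphic. We refer to [FK] for a survey of the density property.

**Corollary 1.0.3.** *For every $k$ there is a $k$-parameter family of smooth affine surfaces with the density property which are Stein deformation equivalent, have isomorphic cylinders, and are pairwise non-biholomorphic.*

We also obtain, for these surfaces, a holomorphic version of the uniqueness theorem in [FKZ].

**Corollary 1.0.4.** *For $d\ge d_0$, every effective holomorphic $\mathbb C^*$-action on $X_a$ is holomorphically conjugate to $\lambda.(x,y,z)=(\lambda x,\lambda^{-1}y,z)$.*

**1.0.5.** The idea of the proof is as follows. We join a large piece of $X_a$ to a larger piece of $X_b$ by an increasing family of Runge domains. Near the homology of the surface, their Kähler–Einstein metrics look like multi-Taub–NUT metrics, whose $d$ centres form a moving configuration. We show that its total displacement is small.

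There are two difficulties. The metrics may collapse, and nothing is known a priori about their curvature. Moreover, while they collapse, the obvious bound for the speed of the configuration is not integrable.

Section 2 introduces the metrics and their local models. In Section 3 we show that the topology of $X_a$ rules out singularities in the collapsed region. This is used in Section 4 to show that a local model can always be improved. In Section 5 we control the motion of the configuration by a Schwarz lemma on a space of leaves, in the spirit of Loewner's theory. Section 6 contains the proofs of the results above.

## 2. Preliminaries

Throughout, $X$ is a Danielewski surface of degree $d\ge3$ and $\Omega_X=dz\wedge dx/x$. The surface $X$ is simply connected, and $H_2(X)$ is the negative definite root lattice $A_{d-1}$.

We put $d^c=\operatorname{Im}\partial$, so that $dd^c=i\partial\bar\partial$, and $|\Omega|^2=\frac14\Omega\wedge\overline\Omega$. In the presence of a circle action, a bar over a function or a real tensor denotes its average. Constants $C,c$ are absolute unless stated otherwise.

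A *local cover* of a region of bounded curvature is a ball of fixed radius in a tangent space, with the pulled back metric. All $C^k$-estimates are taken on local covers.

### 2.1. Kähler–Einstein metrics on sublevel sets

**2.1.1.** A strictly pseudoconvex domain $D\Subset X$ carries a unique complete Kähler metric with Kähler form $dd^c\varphi$ and volume form $e^\varphi|\Omega_X|^2$ [CY2]. The function $\varphi$ decreases when $D$ grows. Holomorphic functions $D\to\{|\zeta|<1\}$ have bounded gradient [Ya]. This bounds the metric from below, so locally bounded families of such $\varphi$ are precompact in $C^\infty_{\rm loc}$.

**Lemma 2.1.2.** *Let $G$ be a strictly plurisubharmonic Morse function near the compact set $\{G\le1\}\subset X$. Let $0$ and $1$ be regular values, and put $D_t=\{G<t\}$ for $0\le t\le1$.*

(a) *Each $D_t$ carries a complete metric as above, with potential $\varphi_t$.*

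(b) *The potential $\varphi_t$ is nonincreasing in $t$ and continuous in $C^\infty_{\rm loc}$.*

(c) *Let $t_i\to t$. Let $E_i\subset D_{t_i}$ be connected sets of diameter at most $1$ which contain points tending to $\partial D_t$. Then the Euclidean diameter of $E_i$ tends to $0$.*

*Proof.* For regular $t$ we have, with constants depending only on $G$,
$$e^{\varphi_t}\asymp\frac{|dG|^2+t-G}{(t-G)^3}.\tag{1}$$
The upper bound comes from an inscribed bidisc with radii $c\sqrt{t-G}$ and $c(t-G)/(|dG|+\sqrt{t-G})$. The lower bound comes from the subsolutions
$$-2\log(t-G)-C\quad\text{and}\quad-3\log(t-G)+\log\sum|f_j|^2-C,$$
where the holomorphic functions $f_j$ generate the ideal of the critical set of $G$. Taking limits, we get a solution satisfying (1) for every $t$.

Any two such solutions $\varphi,\varphi'$ coincide. Indeed, let $\chi$ be the potential of a larger domain. Then $(1-\kappa)\varphi+\kappa\chi$ is a subsolution, and its difference with $\varphi'$ tends to $-\infty$ at the boundary. So it is at most $\varphi'$, and we let $\kappa\to0$. This gives (b).

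As in [MY], $\Delta\varphi_t$ is constant, so the gradient estimate [CY1] bounds $|\nabla\log(\varphi_t+C)|$. This bound passes to the limit and gives (a).

It also shows that in (c) all of $E_i$ tends to $\partial D_t$. If $E_i$ accumulates at a smooth boundary point, the Schwarz lemma for a peak function shows that it shrinks to this point along a subsequence. Otherwise it accumulates only on the finite critical set. ∎

**2.1.3.** For nearby times $t<t'$, the function $\varphi_t-\varphi_{t'}\ge0$ solves a linear elliptic equation. By Harnack's inequality, on any compact set we may therefore reparametrize time locally so that $\varphi_t$ is Lipschitz with values in $C^\infty$. Then $\dot u=-\partial_t\varphi_t\ge0$ exists for almost all $t$ and satisfies $\Delta\dot u=2\dot u$. Where the curvature is bounded,
$$|\nabla^k\dot u|\le C_k\dot u.\tag{2}$$

### 2.2. The models

**2.2.1.** Let $\sum a_j=0$, $\delta=\max|a_j|\le1/100$ and $0<s\le2/d$. Put $\beta=ds/2$ and $\alpha=1-\beta$. For $P=(z,\mu)\in\mathbb C\times\mathbb R$ let $l_j=|P-(a_j,0)|$. The formulas
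$$|x|^2=e^{2\alpha\mu/s}\prod(l_j+\mu),\qquad|y|^2=e^{-2\alpha\mu/s}\prod(l_j-\mu)\tag{3}$$
identify $X_a/S^1$ with $\mathbb R^3$.

The Gibbons–Hawking metric on $X_a$ is
$$V\,dP^2+s^2V^{-1}\theta^2,\qquad V=\alpha+\frac s2\sum l_j^{-1},$$
where $\theta$ is a connection form, see [LB1]. Its volume form is $|\Omega|^2$, where $\Omega=s\,dz\wedge dx/x$. Its Kähler form is $dd^c\psi$, where
$$\psi=\alpha\big(\mu^2+|z|^2/2\big)+s\sum l_j .$$
If $\xi$ generates the circle action, then $d^c\psi(\xi)=s\mu$.

We write $M(R)=\{|P|\le R\}$. On $1/5\le|P|\le R$ the metric has bounded geometry on local covers, uniformly in $d,a,s$, and the orbits have length $\asymp s$.

**2.2.2.** The set $\Gamma=\{\mu=0,\ |z|\le\delta\}$ contains spheres $S_{ij}$ lying over arcs from $a_j$ to $a_i$. They represent the roots of $H_2$. On $\Gamma$ we have $\psi=O(\delta)$ and $|x|,|y|\le2\delta$, while $M(2)\supset\{|x|,|y|,|z|\le1\}$.

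Let $h$ be holomorphic on $M(2)$ with $|h|\le1$, and write
$$h=h_0(z)+\sum_{k>0}\big(x^kh_k(z)+y^kh_{-k}(z)\big).$$
Cauchy's inequalities give, for every $o\in\Gamma$,
$$\int_{S_{ij}}h\,\Omega=2\pi is\int_{a_j}^{a_i}h_0\,dz=2\pi is\,(a_i-a_j)\big(h(o)+O(\delta)\big).\tag{4}$$

### 2.3. Charts

From now on $D$ is a Runge open subset of $X$ of the form $D_t$. For small $r>0$ we let $g$ be $r^{-2}$ times its Kähler–Einstein metric. Thus $\operatorname{Ric}g=-r^2g$, and the Kähler form is $\omega=r^{-2}dd^c\varphi$.

**Definition 2.3.1.** An *$\varepsilon$-chart of radius $R$* is an open holomorphic embedding into $D$ of a neighbourhood of some $M(R)$, which induces an isomorphism onto $H_2(X)$, together with a real function $w$ and a holomorphic function $H$ on $M(R)$ such that
$$\operatorname{vol}_g=e^{r^2(\psi+w)}\,|e^H\Omega|^2,\qquad|w|\le\varepsilon,\quad|\operatorname{Re}H|\le\varepsilon.\tag{5}$$
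If no radius is mentioned, it is $10$.

**2.3.2.** By (5), $\omega=dd^c(\psi+w)$, so $w$ solves a Monge–Ampère equation. We fix a small absolute constant $\varepsilon$ and assume $r^2\le\varepsilon$. By Savin's small perturbation theorem [Sa], $w$ is $O(\varepsilon)$ in every $C^k$ on $1/4\le|P|\le R-1$. We call the region $2\le|P|\le8$ the *neck*.

The exact sequence of the pair $(X,X\setminus M(1))$ contains the map $A_{d-1}\to A_{d-1}^*$. It yields the following two facts.

- The map $H_2(X\setminus M(1))\to H_2(X)$ is zero.
- The group $H_1(X\setminus M(1))$ is $\mathbb Z/d$, generated by an orbit in the neck.

A loop in $X\setminus M(1)$ which generates this group is called *essential*.

**Lemma 2.3.3.** *Suppose the equation in (5) holds on $M(11)$, with $|\operatorname{Re}H|\le b$ everywhere and $|w|\le b$ on the boundary, where $b$ is small. Then $|w|\le C(b+r^2)$.*

*Proof.* Apply the maximum principle to $w\mp\kappa(1+\max\psi-\psi)$, where $\kappa$ is a large multiple of $b+r^2$. ∎

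**Lemma 2.3.4.** *Fix $d$ and $\varepsilon'>0$. Let $D$ be the intersection of $X_a$ with the unit ball of $\mathbb C^3$, and let $a\to0$.*

(a) *The potential $\varphi$ is uniformly bounded on the ball of radius $1/2$.*

(b) *For every sufficiently small fixed $r$, the domain $D$ eventually has an $\varepsilon'$-chart of radius $11$. Its configuration is a multiple of $a$, with $s=2/d$ and $\delta\to0$.*

*Proof.* Let $\nu=1-|x|^2-|y|^2-|z|^2$, and take $\psi$ with $s=2/d$. Then $\psi-3\log\nu-C$ is a subsolution. Inscribed bidiscs give the matching upper bound away from $0$, and the maximum principle extends it across $0$. Hence $\varphi+3\log\nu$ is bounded in terms of $d$, which proves (a).

Pull back any limit of $\varphi$ by $(u,v)\mapsto(u^d,v^d,uv)$. It equals, up to an additive constant, the Cheng–Yau potential of $\{|u|^{2d}+|v|^{2d}+|uv|^2<1\}$. This follows from the uniqueness argument in Lemma 2.1.2, with a small multiple of $\log(|u|^2+|v|^2)$ added to the subsolution.

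By symmetry, this potential has the expansion $c_0+c(|u|^2+|v|^2)+O(|(u,v)|^4)$. For $a=0$ we have $\psi=|u|^2+|v|^2$. After a weighted rescaling of $(x,y,z)$ we thus get the equation in (5), with $H$ constant and $w=O(r^2)+o(1)$ in $C^2$ near $\partial M(11)$. The equation then gives $H=O(r^2)+o(1)$, and Lemma 2.3.3 applies. ∎

## 3. The thin part

In this section $D$ has an $\varepsilon$-chart. We multiply $g$ by a fixed constant so that points outside $M(2)$ are at distance greater than $100$ from $M(1)$. This only affects constants.

### 3.1. An energy bound

We use the theorem of Cheeger and Tian [CT, Theorem 0.8]. On a complete Einstein $4$-manifold with $|\operatorname{Ric}|\le3$, if $\sigma\le1$ and $\int_{B(y,\sigma)}|\mathrm{Rm}|^2\le\varepsilon_0$, then $|\mathrm{Rm}|\le C\sigma^{-2}$ on $B(y,\sigma/2)$. No lower volume bound is needed. The chopping and iteration in the next proof are adapted from the same paper.

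**Lemma 3.1.1.** *If $B(x,1)$ is disjoint from $M(1)$, then $\int_{B(x,1/2)}|\mathrm{Rm}|^2\le C$.*

*Proof.* Let $E(t)$ be the energy $\int|\mathrm{Rm}|^2$ of $B(x,t)$, and let $t+5\sigma\le1$. Let $\varrho(y)$ be the largest $\varrho\le\sigma/C_1$ with $|\mathrm{Rm}|\le\varrho^{-2}$ on $B(y,\varrho)$. For suitable $C_1$, either $\varrho(y)=\sigma/C_1$ or $B(y,C_1\varrho(y))$ has energy at least $\varepsilon_0$.

Choose a maximal disjoint family of balls $B(y,\varrho(y)/100)$ with centres in $B(x,t+4\sigma)$. By Bishop–Gromov, at most $C\sigma^{-4}$ of them have the maximal radius. At most $C\min(2^{4j},E(t+5\sigma))$ of the others have $\varrho\asymp2^{-j}$. Averaging over $t'\in[t+2\sigma,t+3\sigma]$, we find a sphere $\partial B(x,t')$ which meets only
$$n\le C\sigma^{-4}\big(1+E(t+5\sigma)\big)^{3/4}$$
of the balls $B(y,\varrho(y))$.

After smoothing $\varrho$, the metric $\varrho^{-2}g$ has bounded curvature. We apply the chopping construction of [CG1] in this metric. It gives a compact domain $Z\supset B(x,t')$ whose boundary lies within distance $1/100$ of the sphere. This boundary is a level set of a function with gradient bounded below and Hessian bounded above.

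Hence $\partial Z$ has bounded curvature and second fundamental form, and it is covered by $Cn$ intrinsic balls of a fixed small radius. The boundary term in the Gauss–Bonnet formula for $(Z,g)$ is therefore $O(n)$. By Gromov's estimate for short generators [Gr1], the loops in each of these balls contribute a bounded number of generators to $\pi_1(\partial Z)$. So all Betti numbers of $\partial Z$ are $O(n)$.

Since $H_2(Z)\to H_2(X)$ vanishes, Mayer–Vietoris shows that $H_2(\partial Z)\to H_2(Z)$ is onto. Thus $\chi(Z)\le Cn$, and Gauss–Bonnet gives
$$E(t)\le C\sigma^{-4}\big(1+E(t+5\sigma)\big)^{3/4}.$$
Since $E(1)<\infty$, iteration with $\sigma=2^{-j}/20$ bounds $E(1/2)$. ∎

### 3.2. Thin points and the circle action

Let $\rho(x)$ be the length of a shortest geodesic loop $f_x$ at $x$. The *action* of a loop is the integral of $d^c\varphi$ over it. Up to sign and modulo $2\pi$, this is the holonomy angle of the canonical bundle $K$.

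**Definition 3.2.1.** A point $x$ is *$\Lambda$-thin* if

- $|\mathrm{Rm}|\le\Lambda$ on $B(x,1/\Lambda)$;
- $\operatorname{vol}B(x,1)\ge\rho(x)/\Lambda$;
- $f_x$ is essential, its holonomy is within $\Lambda\rho(x)$ of the identity, and its action has absolute value at most $\Lambda\rho(x)$.

For large $d$, points of the neck are $\Lambda$-thin with an absolute $\Lambda$, and $\rho\asymp s\le2/d$ there.

**Lemma 3.2.2.** *Consider a sequence of domains with $\Lambda$-thin points $x$ such that $\rho=\rho(x)\to0$. Let $y$ be joined to $x$ by a path of bounded length, a fixed neighbourhood of which misses $M(1)$ and has bounded curvature. Then $y$ is $\Lambda'$-thin with $\Lambda'$ bounded, and $\rho(y)\asymp\rho$. The loop $f_y$ is unique up to orientation and is the continuation of $f_x$.*

*Proof.* The loop $f_x$ defines a deck transformation $\gamma$ of the local cover, which is $O(\rho)$-close to the identity in every $C^k$. This remains true when we continue $\gamma$ along the path. By Bishop–Gromov, small fixed balls at $y$ have volume at least $c\rho$. So $\rho(y)\ge c\rho$, and there are $O(1/\rho)$ deck transformations at $y$.

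The powers of $\gamma$ already provide $c/\rho$ of them. Hence only $O(R)$ have displacement at most $R\rho$. The flat limit of $\rho^{-2}g$ at $y$ therefore has fundamental group $\mathbb Z$. Let $\gamma_0$ be a generator, with $\gamma=\gamma_0^p$.

The action of $\gamma_0$ is $1/p$ times that of $\gamma$, up to $O(\rho^2)$. So its limiting linear part lies in $SU(2)$. This linear part has a fixed vector, so it is trivial. Then $\gamma_0$ is also $O(\rho)$-close to the identity, and continuing it back to $x$ gives a loop of length about $\rho/p$. Thus $p=1$. ∎

**3.2.3.** We orient these loops by their class in $\mathbb Z/d$. On the set of $\Lambda$-thin points with $\rho$ small they give rise to a free circle action, as in [CG2]. We need a canonical choice of this action.

Along a loop close to $f_x$, the holonomy has a small logarithm. Use it to correct the Levi-Civita connection by a parallel skew endomorphism so that the holonomy becomes trivial. We require the acceleration of the loop to be parallel for the corrected connection.

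After dividing lengths by $\rho$, this equation is an $O(\rho)$-perturbation of the same equation in flat $\mathbb R^3\times S^1$. The perturbation is $O(\rho)$ together with all derivatives in the base point and in the metric. In the flat case the solutions are the fibres, and they are nondegenerate once a base point is fixed. The implicit function theorem gives a unique solution through each point. By uniqueness, these solutions are the orbits of an action.

On a local cover, choose holomorphic coordinates $(z,\tau)$ which straighten the holomorphic vector field $(\gamma-\mathrm{id})/\rho(x)$. Then, in every $C^k$,
$$e^{i\vartheta}.(z,\tau)=\big(z,\ \tau+i\rho(x)\vartheta/2\pi\big)+O(\rho^2).\tag{6}$$
A variation $\dot g$ of the metric changes the right-hand side by $O(\rho^2\|\dot g\|)$. By (6), $\bar\omega=\omega+O(\rho)$.

Let $m(x)$ be the action of the orbit through $x$. Then $m/2\pi r^2$ is a moment map for $\bar\omega$, so $|dm|\asymp r^2\rho$. We put $\Sigma=\{m=0\}/S^1$, with the metric $g_\Sigma$ induced by $\bar g$.

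### 3.3. Absence of singularities

**Proposition 3.3.1.** *There are absolute constants $d_0,\Lambda_0$ with the following property. Let $d\ge d_0$, and let $x\notin M(2)$ be $\Lambda$-thin, with $\rho(x)$ small in terms of $\Lambda$. Then $|\mathrm{Rm}|\le\Lambda_0$ on $B(x,2)$.*

*Proof.* Take a sequence with $\rho(x)\to0$ and pass to a pointed Gromov–Hausdorff limit. By Lemma 3.1.1 and [CT], the curvature on $B(x,50)$ is locally bounded away from a finite set $S$ of points where energy concentrates.

By 3.2.2 and 3.2.3, the limit is a smooth $3$-manifold near $x$. Geodesics in Ricci limit spaces do not branch [De]. So for $y\in B(x,20)\setminus S$, the geodesics from $y$ to the points near $x$ cannot all meet $S$. Hence $y$ is joined to $x$ off $S$. Over $B(x,20)\setminus S$ our manifolds are therefore circle bundles with essential fibres, and their bases converge smoothly.

Suppose $p\in S\cap B(x,10)$. Enclose $p$ by a very small smooth surface in the limit. Take the domain bounded by its preimage, and add all complementary components which do not contain $x$. By the connectedness just shown, the result is still small. Since $H_1(X)=0$, each of its components $Z$ has connected boundary.

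This boundary is a circle bundle with some Euler number $e$. Its fibre has order $d$ in $H_1(X\setminus M(1))$, so $d$ divides $e$. Moreover $Z$ has signature $0$ by 2.3.2.

The boundary has bounded curvature and second fundamental form, and its volume tends to $0$. Averaging its metric and then shrinking the fibres changes the eta invariant by at most a constant times this volume. The adiabatic limit of the eta invariant is $\pm(e/3-\operatorname{sign}e)$ [Ou]. The signature theorem [APS] thus gives
$$\frac1{4\pi^2}\int_Z\big(|W^+|^2-|W^-|^2\big)=\pm(e-3\operatorname{sign}e)+o(1).$$

By Lemma 3.1.1, $|e|$ is bounded by an absolute constant. Taking $d_0$ larger than this constant, we get $e=0$. For a Kähler–Einstein metric $|W^+|$ is a fixed multiple of the scalar curvature, and $\operatorname{vol}Z\to0$. So the energy of $Z$ tends to $0$, contradicting $p\in S$.

Thus the curvature is bounded on $B(x,5)$. The energy of this ball tends to $0$ with its volume, and [CT] gives the absolute bound. ∎

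Applying this and Lemma 3.2.2 finitely many times, starting from the neck, we obtain the following.

**Corollary 3.3.2.** *Given $L$, if $d$ is large enough, all points outside $M(2)$ within distance $L$ of the neck are $\Lambda(L)$-thin. There $\rho\asymp s$, with constants depending on $L$.*

### 3.4. Lagrangian tori

The next lemma is the only place where we use that $D$ is Runge.

**Lemma 3.4.1.** *There is no sequence of simple closed curves $\ell\subset\Sigma$, consisting of orbits of $\Lambda$-thin points outside $M(2)$ with $\rho\to0$, such that*

- *the length, the geodesic curvature $k_g$ and its derivatives are bounded;*
- *$\int_\ell k_g\to0$ and $\int_\ell|\nabla\log\rho|\to0$.*

*Proof.* The preimage of $\ell$ is an $\bar\omega$-Lagrangian torus. The averaging homotopy writes the difference between $r^{-2}d^c\varphi$ and its average as an $O(\rho)$ form plus an exact form. Moser's isotopy therefore moves the torus by $O(\rho)$ to an embedded $\omega$-Lagrangian torus $T$. The fibre class $f$ of $T$ has action exactly $0$.

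The tangent planes of $T$ define a unit section of $K|_T$. Let $iA$ be its connection form; up to sign, $A$ is the mean curvature form. Comparing this section with $\Omega_X$ gives, for every loop $l$ on $T$,
$$\int_ld^c\varphi=-\pi\operatorname{Maslov}(l)-\int_lA.$$
Here $\int_fA\to0$. So $f$ has Maslov index $0$, and then $\int_fA=0$.

Along a horizontal lift of $\ell$, the form $A$ is $\pm(k_g-\partial_n\log\rho)+o(1)$. Closing up the lift along a fibre, we get a second generator of $H_1(T)$ on which $\int A\to0$. Consequently every loop on $T$ with positive Maslov index has negative action.

Since $D$ is Runge, $\varphi$ agrees near $T\cup M(2)$ with a strictly plurisubharmonic exhaustion of $X$. The completion of the resulting Liouville structure is the standard one [EG], whose end is the cone over $S^3/\mathbb Z_d$. A sublevel set of $\psi+w$ between $M(1/2)$ and $M(1)$ is a Liouville subdomain, after changing the primitive by an exact form. By Gray's theorem its boundary is the standard $S^3/\mathbb Z_d$.

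Remove this subdomain, pass to the $d$-fold cyclic cover given by 2.3.2, and fill in the inner boundary with a ball. We get an exact symplectic manifold which is standard at infinity. By [Gr2] it is $\mathbb R^4$.

A component of the preimage of $T$ is then an embedded Lagrangian torus in $\mathbb R^4$. Its actions and Maslov indices are pulled back from $T$. By Viterbo's theorem [Vi] it carries a loop with positive action and positive Maslov index. This is a contradiction. ∎

## 4. Improving a chart

**Proposition 4.0.1.** *Given $\varepsilon'>0$, there are $d_0,r_0,\delta_*>0$ with the following property. Let $d\ge d_0$ and $r\le r_0$, and let $D$ have an $\varepsilon$-chart $M$ with $\delta\le\delta_*$. Then $D$ has an $\varepsilon'$-chart $M'$ of radius $11$ such that*
$$s'=s(1+O(\varepsilon)),\qquad\delta'=O(\delta),\qquad P'=P+O(\varepsilon)\ \text{ on the neck of }M.$$

To prove this, we take a sequence of $\varepsilon$-charts with $d\to\infty$, $r\to0$ and $\delta\to0$, so that also $s\to0$. We construct $M'$ along a subsequence. We may assume that $ds/2$ converges to some $\beta\in[0,1]$.

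### 4.1. The limit

**4.1.1. The exterior.** By Corollary 3.3.2, the circle quotients of $D\setminus M(2)$ converge smoothly to a complete $3$-manifold with boundary. The local covers converge to Ricci-flat Kähler surfaces with the nowhere vanishing Killing field $\xi_\infty=\lim\xi/s$.

The functions $m/2\pi r^2s$ are bounded on the neck by (5). So they converge to a global moment map $\mu$. In particular $m/s\to0$, which means that $\xi_\infty$ preserves the local parallel holomorphic $2$-forms.

Thus the limit has Gibbons–Hawking form. That is, its quotient metric is $Vg_0$, where $g_0$ is flat, $V=|\xi_\infty|^{-2}$ is $g_0$-harmonic, and $d\mu$ is $g_0$-parallel.

**Lemma 4.1.2.** *The limit of the neck extends inwards to a flat ball. On this ball $V$ extends to a positive solution of $\Delta V=-4\pi\beta\,\delta_{\{0\}}$, and $\mu(0)=0$.*

*Proof.* Here we average with the circle action of the model. Normalize $\operatorname{Im}H=0$ at some point. On the sphere $|P|=9$ the function $H$ differs from its average by $O(s)$. By the maximum principle the same holds inside. So $H$ converges to a function $h(z)=O(\varepsilon)$.

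Put $\tilde z=\int_0^ze^h\,dz$ and $\tilde\Omega=e^h\Omega=s\,d\tilde z\wedge dx/x$. Then $\operatorname{vol}_g/|\tilde\Omega|^2\to1$ uniformly on $M(9)$.

Let $\tilde\mu=s^{-1}d^c(\psi+\bar w)(\xi)$. This function vanishes at the $d$ fixed points and is strictly monotone along the fibres of $z$. So $(\tilde z,\tilde\mu)$ are coordinates on $M(8)/S^1$. In these coordinates
$$\bar g=V_1\,d\tilde\mu^2+V_2\,|d\tilde z|^2+s^2V_1^{-1}\theta^2 .$$
The form $d\theta$ is closed and has flux $2\pi$ around each fixed point. As in [LB2], this means that
$$\partial_{\tilde\mu}^2V_2+\Delta_{\tilde z}V_1=-2\pi s\sum_j\delta_{\{(\tilde z(a_j),0)\}}.\tag{7}$$

The ratio $V_2/V_1$ equals $\operatorname{vol}_{\bar g}/|\tilde\Omega|^2$. It is at least $1-o(1)$, by concavity of $\sqrt{\det}$. On the other hand $w-\bar w=O(s)$ on the neck, so Stokes' theorem shows that the volumes of $M(8)$ for $g$ and $\bar g$ differ by $o(s)$.

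Hence $V_2-V_1\to0$ in $L^1$, while $V_1$ is bounded in $L^1$. On the neck both functions converge to $V$. Passing to the limit in (7) proves the lemma. ∎

**Lemma 4.1.3.** *The flat manifold $B$ obtained by gluing in this ball is $\mathbb R^3$, and $V=\alpha+\beta/|P|$ with $\alpha\ge0$.*

*Proof.* Compare [Bi] and [SZ] for related Liouville theorems. We first show that $g_0$ is complete.

Away from the pole, $(B,Vg_0)$ with the weight $|\xi_\infty|$ has nonnegative $4$-dimensional Bakry–Émery curvature [Lo], and $V$ is harmonic for it. The gradient estimate shows that $|d\log V|_{Vg_0}\to0$ at infinity. Equivalently, $|dV^{-1/2}|_{g_0}\to0$.

Suppose $g_0$ is incomplete. Take a point close to the ideal boundary and the largest ball, of radius $R$, on which its exponential map is defined. We may assume that this ball avoids the pole. Some radius leaves every compact set and so has infinite $Vg_0$-length. Along it $V^{-1/2}=o(R-l)$, where $l$ is the flat arc length. This contradicts Harnack's inequality $V\le C(R-l)^{-2}$.

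So $B$ is a quotient of $\mathbb R^3$ by a freely acting group which preserves $\mu$ and the orientation. This group consists of translations of the $z$-plane. Suppose it is nontrivial. Then the positive superharmonic function $V$ is constant, and $\{\mu=0\}$ is a flat cylinder or torus. It contains a noncontractible simple closed curve outside the glued ball. Such a curve has total geodesic curvature $0$, which contradicts Lemma 3.4.1.

Thus $B=\mathbb R^3$, and Liouville's theorem gives the formula for $V$. ∎

Replacing $s$ by $ks$ divides $P$ by $k$ and multiplies $V$ by $k^2$. We choose $s'=s(1+O(\varepsilon))\le2/d$ so that $\alpha+\beta=1$ in the limit. From now on we use this normalization and write $P=(\tilde z,\mu)$ on $B$.

### 4.2. The new coordinates

**4.2.1.** The limit has the Kähler potential $\psi_\infty=\alpha(\mu^2+|\tilde z|^2/2)+2\beta|P|$. On the neck, the limit of $\psi+w$ is an invariant potential with the same moment map. So the two differ by a harmonic function of $\tilde z$, which is defined on a full disc.

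Subtract this function from $\psi+w$, and glue the result across the neck to the pullback of $\psi_\infty$. On an arbitrarily large fixed sublevel set we get a bounded function whose $dd^c$ is $(1+o(1))\omega$. We use it as a weight in Hörmander's estimate.

The function $\tilde z$ and the form $\tilde\Omega$ are holomorphic on $M(8)$. Glue them across the neck to smooth approximations of the limit function $\tilde z$ and of the limit parallel form. The latter is globally defined, since the exterior of a ball in $B$ is simply connected. The $\bar\partial$-errors are $o(1)$ and vanish on $M(3)$.

Solving $\bar\partial$ gives a holomorphic function $z'$ and a holomorphic $2$-form $\eta$. The corrections tend to $0$ in $L^2$ for the measure $\operatorname{vol}_g/s$. Hence they tend to $0$ smoothly outside $M(2)$, and uniformly inside by the maximum principle. In particular $\eta$ has no zeros.

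**4.2.2.** On a local cover outside $M(2)$, the deck transformation $\gamma$ preserves $z'$ and $\eta$. So it is the time-$T$ map of the Hamiltonian field $Z$ of $z'$, where $T$ is a holomorphic first integral. With the normalization $Z\to\xi_\infty$, we have $T/2\pi s'\to1$. By Hartogs' theorem $T$ extends over $M(2)$.

The field $TZ/2\pi$ generates a holomorphic circle action outside $M(2)$. By analytic continuation it does so inside as well. Replace $z'$ by the nearby primitive of the closed form $T\,dz'/2\pi s'$. Then $\eta$ is invariant and $s'z'$ is its moment map, as in the model.

Since the action is effective and preserves $\eta$, its fixed points have weights $(1,-1)$ and it is free elsewhere. Average the weight of 4.2.1 and take the associated real moment map, which vanishes at the fixed points. Together with $z'$ it gives a local homeomorphism from the orbit space to $\mathbb R^3$. This map is close to the standard one near the outer boundary, so it is a homeomorphism over a large ball.

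Hence the fibres of $z'$ are annuli, except for nodal fibres over distinct values $a'_j$. There are $d$ such values, since $b_2=d-1$. The numbers $2\pi is'(a'_i-a'_j)$ are the periods of $\eta$ over the roots, so $a'_i-a'_j=O(\delta)$ by (4). The new spheres meet $\Gamma$, because the intersection form is nondegenerate. So $a'_j\to0$. We translate $z'$ to achieve $\sum a_j'=0$.

**4.2.3.** Over $|z'|\le50$ choose holomorphic sections near the heights $\mu=100$ and $\mu=-100$, converging to the discs $x=\text{const}$ and $y=\text{const}$ of the limit model. They are obtained from smooth sections by solving a $\bar\partial$-equation in one variable and moving along the complexified action.

Define $x'$, of weight $1$, to be constant on the upper section. Define $y'$, of weight $-1$, to be constant on the lower one. The constants are those prescribed by (3). Linearizing the action at the fixed points shows that $x'$ and $y'$ are holomorphic, and that each vanishes simply on one branch of every nodal fibre. So
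$$x'y'=e^{k(z')}\prod(z'-a'_j)$$
for a holomorphic function $k$.

Over $|z'|=40$, the functions $s'\log|x'|$ and $s'\log|y'|$ converge to the values given by (3). Hence $s'\operatorname{Re}k\to0$ on $|z'|\le40$, and we absorb $e^k$ into $y'$.

Now $(x',y',z')$ identifies our region with an open subset of $X_{a'}$ containing $M'(30)$. Outside $M(3)$, the coordinates $P'$ converge to $P$, and $\omega-dd^c\psi'\to0$ smoothly.

### 4.3. The new potential

Let $\Psi=r^{-2}\log(\operatorname{vol}_g/|\Omega'|^2)$, so that $dd^c\Psi=\omega$. Averages and the field $\xi$ now refer to the new model.

We first treat $\Psi-\bar\Psi$. Since $\operatorname{Ric}\le0$, the function $|\xi|_g^2$ is subharmonic. So $|\xi|_g\le Cs$ on all of $M'(20)$. In the model metric $\omega'=dd^c\psi'$ this gives
$$|\iota_\xi\omega|^2\le Cs^2\operatorname{tr}_{\omega'}\omega.$$
By Stokes' theorem the trace has bounded mean value.

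Let $Q=\xi^{1,0}(\Psi-\bar\Psi)$. We have just shown that $\bar\partial Q=O(s)$ in the normalized $L^2$-norm of the model. Apply Hörmander's estimate on a sublevel set of $\psi'$ containing $M'(12)$. It shows that $Q$ is within $O(s)$ of a holomorphic function of average zero. Integrating $\xi\Psi=2\operatorname{Re}Q$ along orbits, we see that $\Psi-\bar\Psi$ is within $O(s)$ of a pluriharmonic function in this norm.

Next consider $v=\bar\Psi-\psi'$. Where $|P'|\ge6$ we have $dd^cv\to0$. There also $\partial_{\mu'}v\to0$, because both moment maps converge to $\mu$. On the upper section, $v$ is a harmonic function of $z'$ plus $o(1)$. This description propagates down the fibres with $6\le|z'|\le20$, and then across the lower section by the maximum principle. So it holds near $\partial M'(11)$.

Altogether $\Psi=\psi'+w'+2r^{-2}\operatorname{Re}H'$, where $H'$ is holomorphic. Near $\partial M'(11)$ we have $w'\to0$ in $L^2$ and $dd^cw'\to0$, so $w'\to0$ uniformly there. Since $r^2\Psi\to0$ there, $\operatorname{Re}H'\to0$ on the boundary and hence inside. By Lemma 2.3.3, $w'\to0$ on $M'(11)$. This proves Proposition 4.0.1. ∎

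## 5. Moving charts

### 5.1. One step

Let $D_t$ be a family of Runge domains as in Lemma 2.1.2. Suppose $D_{t_0}$ has an $\varepsilon'$-chart $M$ of radius $11$, where $\varepsilon'\le\varepsilon/2$. Put $u=\varphi_{t_0}-\varphi_t$. At time $t$, the equation in (5) holds with $w-u/r^2$ in place of $w$.

Let $t_1$ be the first time at which $u=c_1r^2\varepsilon$ at a chosen point of the neck, where $c_1$ is a small absolute constant. If there is no such time, let $t_1=1$ and call the step *incomplete*.

As long as $M$ is an $\varepsilon$-chart, Corollary 3.3.2 and (2) apply. They show that the values of $u$ on $2\le|P|\le10$ are comparable, and that the metric there changes by $O(c_1\varepsilon)$. By the maximum principle, $u\le r^2\varepsilon/4$ on $M(10)$. Hence $M$ remains an $\varepsilon$-chart until $t_1$.

Moreover, $(\max u)(\psi+w)-u/r^2$ has no interior maximum in $M(10)$, by the Monge–Ampère equation. So for small $r$, a complete step ends with
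$$u\ge c_2r^2\varepsilon\quad\text{on }M(10),\tag{8}$$
where $c_2>0$ is absolute.

We now put $\varepsilon'=c_2\varepsilon/4$. We choose $d_0$ large enough for Sections 3 and 4, and fix $d\ge d_0$. Then we fix $r$ small enough for Proposition 4.0.1 and Lemma 2.3.4. From here on, constants may depend on $d$, on $r$, and on a compact set in which the classes $[a]$ are assumed to stay. Distances between classes refer to the Fubini–Study metric modulo permutations.

At time $t_1$ we replace $M$ by the chart $M'$ of Proposition 4.0.1. Let $A$ be the norm of the class of $e^H\Omega$ in $H^2(X,\mathbb C)$. By (4), $A\asymp s\delta$.

**Lemma 5.1.1.** *For small $\delta$ we have $\delta'\asymp\delta$ and $\operatorname{dist}([a],[a'])\le C\delta$. For a complete step, $A'\le qA$ with a fixed $q<1$.*

*Proof.* Write $e^{H'}\Omega'=e^ke^H\Omega$ on $M(8)$. By (5),
$$2\operatorname{Re}k=-u+r^2(\psi+w-\psi'-w'),$$
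which is bounded. The sets $\Gamma$ and $\Gamma'$ both carry $H_2(X)$, so they have a common point $o$.

Compute the periods of $e^{H'}\Omega'$ by (4) in both charts. Every isometry of $A_{d-1}$ is a permutation up to sign. So we obtain the first two assertions, together with $A'/A=|e^{k(o)}|(1+O(\delta))$. Finally, (8) gives $2\operatorname{Re}k(o)\le-c_2r^2\varepsilon/2+O(\delta)$. ∎

This lemma does not suffice, since $s$ may decrease for an arbitrarily long time while $\delta$ does not. The rest of the section deals with that case.

### 5.2. The surface of leaves

Assume that $s$ is small, and let $t\in[t_0,t_1]$. In the neck, $\{m=0\}$ is close to $\{\mu=0\}$. We continue this hypersurface outwards.

**Lemma 5.2.1.** *There are $\rho_*,\Lambda_1>0$ such that the continuation exists, and consists of $\Lambda_1$-thin points, along every path on which $\rho\le\rho_*$.*

*Proof.* By Lemma 3.2.2 it suffices to show the following. If $x$ is $\Lambda$-thin, $m(x)=0$, and $\rho(x)$ is small in terms of $\Lambda$, then $x$ is $\Lambda_1$-thin with $\Lambda_1$ independent of $\Lambda$.

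The curvature bound is Proposition 3.3.1. The action of $f_x$ is $O(\rho^2)$, so its holonomy has eigenvalues $e^{\pm i\vartheta+O(\rho^2)}$. If $|\vartheta|$ exceeded a large absolute multiple of $\rho$, then $\gamma$ would have a fixed point. This bounds the holonomy.

Thus $\Sigma$ has bounded curvature near $x$. If its injectivity radius at $x$ were very small, it would contain a very short simple closed curve with bounded $k_g$ and bounded derivatives of $k_g$. This contradicts Lemma 3.4.1. Hence $\operatorname{vol}B(x,1)\ge c\rho(x)$. ∎

We equip $\Sigma$ with the metric $\lambda^2=(\text{length of the orbit})^2\,g_\Sigma$. Since $|d\log\rho|_g\le C$, the function $\rho$ is Lipschitz for $\lambda$.

**Lemma 5.2.2.** (a) *The curvature of $\lambda$ is $-r^2\rho^{-2}(1+O(\rho))$.*

(b) *There is a local flow identifying the surfaces $\Sigma_t$ for varying $t$. It shrinks $\lambda$-lengths at a relative rate at least $\dot u/4$, and it changes the conformal structure at a rate $O(\rho\dot u)$.*

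*Proof.* In the coordinates (6), let $F=\log(\operatorname{vol}_g/|dz\wedge d\tau|^2)$. Then
$$dd^cF=r^2\omega,\qquad\partial_tF=-\dot u,\qquad\partial_{\operatorname{Im}\tau}F=O(\rho).$$
The level $m=0$ is given by an equation $\partial_{\operatorname{Re}\tau}F=O(\rho)$. On the slice $\operatorname{Im}\tau=0$ we have
$$\lambda^2=\rho(x)^2e^F\big(|dz|^2+O(\rho)\big).\tag{9}$$
All errors here hold in $C^k$. By (2) and 3.2.3, their time derivatives are $O(\rho\dot u)$. The restriction of $F$ to its critical level has $dd^c$ equal to $r^2$ times the area form of $g_\Sigma$, up to $O(\rho)$. This gives (a).

For (b), average $\partial_t$ over the time-dependent circle action. This changes it by $O(\rho^2\dot u)$. Then add the multiple of $\nabla^{\bar g}m$ which keeps $m=0$. The added field has size $O(\dot u)$ and is parallel to $\partial_{\operatorname{Re}\tau}$ up to $O(\rho\dot u)$.

The resulting flow is equivariant, so it descends to $\Sigma_t$. Along it $\dot z=O(\rho\dot u)$ in $C^1$, and $\dot F=-\dot u+O(\rho\dot u)$. Now (b) follows from (9), after decreasing $\rho_*$. ∎

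**5.2.3.** In the neck, the orbit average of the model coordinate $z$ is a coordinate on $\Sigma$, conformal up to $O(s)$. We use it to replace the inner part of $\Sigma$ by the disc $|z|<4$.

On this disc we take the metric $(2\pi s)^2e^{r^2\chi}|e^{H_0(z)}dz|^2$. Here $H_0$ is the average of $H$, and $\chi$ is a smooth, uniformly strictly subharmonic function equal to $\alpha|z|^2/2+2\beta|z|$ for $|z|\ge2$. We patch this metric with $\lambda^2$ on $3<|z|<4$, where the two differ by a factor $1+O(r^2(\varepsilon+\delta)+s)$.

We obtain a surface $(S_t,\lambda)$ with curvature $\asymp-\rho^{-2}$, where we put $\rho=s$ on the disc. It contains the points $a_j$.

On a $\lambda$-ball of a fixed radius $R_*$ about $z=0$, we have $\rho<\rho_*$. These balls are relatively compact, uniformly in $t$. Indeed, by Lemma 2.1.2(c), short essential loops cannot approach $\partial D_t$.

Pull $\lambda$ back to the ball of radius $R_*$ in the tangent plane at $0$. Let $\zeta$ be a conformal map of this ball onto the unit disc, with $\zeta(0)=0$.

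**Lemma 5.2.4.** *On the ball of radius $R_*/2$,*
$$cs(1-|\zeta|)^C\le\lambda/|d\zeta|\le Cs(1-|\zeta|)^{-C}.$$

*Proof.* At distance $l$ from a point $x$, the curvature is at most $-c(\rho(x)+l)^{-2}$. Let $J$ solve
$$J''=c(\rho(x)+l)^{-2}J,\qquad J(0)=0,\quad J'(0)=1.$$
It grows like $l^{1+c'}$ for some $c'>0$. By Laplacian comparison, $\int_l^\infty dl/J$ is a positive superharmonic function. Near $x$ it equals $\log(\rho(x)/l)+O(1)$. It dominates the Green function, so the Poincaré metric at $x$ is at least $c\lambda/\rho$.

The opposite inequality follows from the embedded disc of radius $c\rho(x)$ about $x$. So $\lambda\asymp\rho\,|d\zeta|/(1-|\zeta|)$. Since $|d\log\rho|\le C\lambda/\rho$, integration along radii gives the claim. ∎

### 5.3. A Schwarz lemma

Let $\zeta$ belong to $(M,t_0)$ and $\zeta'$ to $(M',t_1)$.

**Proposition 5.3.1.** *There is $\kappa\in(0,1)$ with the following property. If $\delta$ is small and $s\le\delta^2$, there is a holomorphic self-map $F$ of the unit disc such that, after renumbering,*
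$$F(\zeta(a_j))=\zeta'(a'_j)+O(s^\kappa)\quad\text{for all }j.$$

*Proof.* Let $f(z)$ be the average of $z'$ under the circle action of $M$. Then $f=z+O(\varepsilon)$, and $z'=f(z)+O(s)$ on $M(6)$ by the maximum principle. Since $s\ll\delta$, each nondegenerate critical point of $f(z)$ persists as a critical point of $z'$. So $a'_j=f(a_j)+O(s)$.

Follow the flow of Lemma 5.2.2 from $t_0$ to $t_1$, and extend it over the glued disc by $f$. On the neck the two maps agree up to $O(s)$. So patching them costs a dilatation $1+O(s)$ and a bounded stretching.

For small $\kappa$, Lemma 5.2.4 shows that the radii of the disc $|\zeta|\le1-s^\kappa$ have $\lambda$-length at most $s^{1/2}$. The flow shrinks $\lambda$. Hence it is defined on this disc throughout the step, and $\rho\le Cs^{1/2}$ along all its trajectories.

Lifting along radii, we obtain an orientation preserving local diffeomorphism $\zeta'=h(\zeta)$ from this disc to the unit disc. It is holomorphic on a fixed neighbourhood of $0$.

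Let $U=\int\dot u\,dt$ along a trajectory. By Lemmas 5.2.2 and 5.2.4, the dilatation $\mathcal K$ of $h$ and its differential satisfy
$$\log\mathcal K\le Cs^{1/2}(1+U),\qquad|Dh|\le e^{-U/4}s^{-1}(1-|h|)^{-C}.$$
Let $J_h$ be the Jacobian, and put $\Theta=(1-|h|)^{-1/2}$. If $U$ exceeds a large multiple of $\log(\Theta/s)$, then $|Dh|\le s$. Otherwise $\mathcal K-1\le s^{1/4}\Theta$. In both cases
$$|\bar\partial h|^2\le s^{1/4}\,\Theta J_h+s^2.\tag{10}$$

Choose a cutoff function $\chi$ supported in our disc, equal to $1$ on $|\zeta|\le1-2s^\kappa$, with $|\nabla\chi|\le Cs^{-\kappa}$. Put $I=\int\chi^2\Theta J_h$. The form $(1-|\zeta'|)^{-1/2}\,i\,d\zeta'\wedge d\overline{\zeta'}$ has a bounded primitive. So integration by parts gives
$$I\le Cs^{-\kappa}\|\chi\,Dh\|_{L^2}.$$
By (10), $\|\chi\,Dh\|_{L^2}^2\le C(I+1)$. Hence $I\le Cs^{-2\kappa}$, and (10) gives $\|\chi\,\bar\partial h\|_{L^2}\le Cs^{1/8-\kappa}$.

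Subtracting a Cauchy transform, we get a holomorphic function $F_1$ on $|\zeta|<1-2s^\kappa$ with $\|h-F_1\|_{L^2}\le Cs^{1/8-\kappa}$. Take $\kappa\le1/24$. By the mean value property, $|F_1|\le1+Cs^\kappa$ on $|\zeta|\le1-3s^\kappa$, and $h-F_1=O(s^\kappa)$ near $0$. Rescaling source and target by factors $1+O(s^\kappa)$ gives $F$. ∎

Apply an automorphism of the disc which moves $\zeta(a_1)$ to $0$, and denote the images of the points $\zeta(a_j)$ by $\zeta_j$. Define $\zeta'_j$ in the same way. By Lemma 5.2.4, $|\zeta_j|\asymp\delta$ for $j\ge2$, and the class $[\zeta_j]$ is within $O(\delta)$ of $[a]$.

**Corollary 5.3.2.** *If $\delta$ is small and $s\le\delta^{2/\kappa}$, then*
$$|\zeta_2'|\le|\zeta_2|(1+Cs^{\kappa/2}),\qquad\operatorname{dist}\big([\zeta_j],[\zeta'_j]\big)\le C\big(|\zeta_2|-|\zeta'_2|\big)+C's^{\kappa/2}.$$

*Proof.* We may assume $F(0)=0$. Then $Q=F/\zeta$ is bounded by $1$, and $\zeta_j'/\zeta_j=Q(\zeta_j)+O(s^{\kappa/2})$. This gives the first inequality. We have $|Q(\zeta_2)|\ge c$, since $\delta'\asymp\delta$. The Schwarz–Pick lemma gives
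$$|Q(\zeta_j)-Q(\zeta_2)|\le C|\zeta_2|\big(1-|Q(\zeta_2)|\big),$$
and the second inequality follows. ∎

## 6. Applications

### 6.1. Proof of the main theorem

Only the implication (4)⇒(1) of Theorem 1.0.1 needs proof. Let $X_a$ be a Runge domain in $X=X_b$. The map $H_2(X_a)\to H_2(X)$ is an isometry between lattices of equal rank and discriminant, so it is an isomorphism.

**6.1.1. The family.** Centre $a$ and $b$ at $0$. Weighted scaling identifies $X_a$ with $X_{\sigma a}$ for every $\sigma>0$. For small $\sigma$, let $D_0\subset X_a$ correspond to the intersection of $X_{\sigma a}$ with the unit ball. Define $D_1\Supset D_0$ in the same way from $X_b$, with a much smaller scaling parameter.

Take suitably scaled defining functions of these two domains, form their regularized maximum, and perturb it to a Morse function. This gives $G$ as in Lemma 2.1.2, with the prescribed $D_0$ and $D_1$. All $D_t$ are Runge in $D_1$, hence in $X$.

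By Lemma 2.3.4, $D_0$ has an $\varepsilon'$-chart with class $[a]$, with $s_0=2/d$, and with $\delta_0\to0$ as $\sigma\to0$. We repeat the step of 5.1, and obtain charts with data $a^{(k)},s_k,\delta_k,A_k$. We can continue as long as $\delta_k$ is small and $[a^{(k)}]$ stays in a fixed compact neighbourhood of $[a]$.

**6.1.2. The total displacement.** By Lemma 5.1.1,
$$s_k\delta_k\le C\delta_0q^k.$$
Put $n=2/\kappa$, and call the index $k$ *collapsed* if $s_k\le\delta_k^n$. The index $0$ is not collapsed.

If $k$ is not collapsed, then $\delta_k^{n+1}\le C\delta_0q^k$. So by Lemma 5.1.1 these steps together move the class by $O(\delta_0^{1/(n+1)})$.

If $k$ is collapsed, then $s_k^2\le C\delta_0q^k$. So the sum of $s_k^{\kappa/2}$ over all collapsed indices is $O(\delta_0^{\kappa/4})$.

Consider a maximal run of collapsed indices starting at $j$. The inequalities of Corollary 5.3.2 telescope along it. Thus $\delta_k\le C\delta_j$ throughout the run, and the class moves by at most
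$$C\delta_j+C\sum s_k^{\kappa/2},$$
where the sum is over the run. Moreover $\delta_j\le C\delta_{j-1}$, and the index $j-1$ is not collapsed.

Summing over all runs, we find $\kappa'>0$ such that for all $k$
$$\delta_k\le C\delta_0^{\kappa'},\qquad\operatorname{dist}\big([a],[a^{(k)}]\big)\le C\delta_0^{\kappa'}.\tag{11}$$
The constants do not depend on $G$ or on the number of steps. So for small $\sigma$ the conditions in 6.1.1 never fail.

The process reaches $t=1$ after finitely many steps. Otherwise the times converge to some $t$. The necks have Kähler–Einstein diameter $O(r)$ and enclose the homology, so they cannot be small in the Euclidean sense. By Lemma 2.1.2(c) they stay in a compact subset of $D_t$. There $u\to0$, contrary to (8).

**6.1.3. The last chart.** Let $M$ be the chart at $t=1$, with index $k$. View $D_1$ inside the unit ball of $\mathbb C^3$. The coordinate functions have bounded gradient in the Kähler–Einstein metric. So they oscillate by $O(r)$ on the neck, and hence on $M(8)$.

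The set $\Gamma$ meets the vanishing spheres of $X_b$, which are close to the origin. Therefore $M(8)$ lies in the ball of radius $1/2$. By Lemma 2.3.4(a) and (5), a constant multiple of $\Omega_X/\Omega$ has modulus bounded above and below on $M(8)$.

The periods of $\Omega_X$ are proportional to the differences $b_i-b_j$. So (4) gives $\operatorname{dist}([a^{(k)}],[b])\le C\delta_k$. Together with (11) this yields
$$\operatorname{dist}([a],[b])\le C\delta_0^{\kappa'}.$$
Letting $\sigma\to0$, we obtain $[a]=[b]$. ∎

### 6.2. Moduli and $\mathbb C^*$-actions

The classes $[a]$ form a variety of dimension $d-2$. So Corollary 1.0.3 follows from Theorem 1.0.1 and 1.0.2.

*Proof of Corollary 1.0.4.* We use the Stein quotient and the slice theorem [Sn]. If the general orbit were not closed, $X=X_a$ would be $\mathbb C^2$ or a line bundle over an open Riemann surface. This is impossible, since $H_2(X)\ne0$. So the quotient is an open Riemann surface, and all fixed points are hyperbolic.

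Since $X$ is simply connected, the quotient is simply connected and no closed one-dimensional orbit has a nontrivial stabilizer. Since $X$ has no nonconstant bounded holomorphic functions, the quotient is $\mathbb C$. Thus $X/S^1\cong\mathbb C\times\mathbb R$, and there are $b_2+1=d$ fixed points.

Let $(e_+,-e_-)$ be the coprime weights at a fixed point. As $K_X$ is trivial and $H^1(X)=0$, the difference $e_+-e_-$ is the same at all fixed points. Suppose it is nonzero. Then an exceptional orbit runs from each fixed point to infinity. So the end of $X$ is Seifert fibred with at least three exceptional fibres, and its fundamental group is not cyclic. But this group is $\mathbb Z/d$.

Hence all weights are $(1,-1)$. The functions of weight $1$ and of weight $-1$ form line bundles on $\mathbb C$, which are trivial. Suitable generators $x,y$ satisfy $xy=\prod(z-b_j)$ and identify $X$ equivariantly with some $X_b$. By Theorem 1.0.1, $[b]=[a]$, so $X_b$ is equivariantly isomorphic to $X_a$ with its standard action. ∎
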